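\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cptwo}{\C\textup{P}^2}
\newcommand{\cpone}{\C\textup{P}^1}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Symplectic isotopy for rational and maximal cuspidal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smooth and nodal symplectic curves in $\cptwo$ have recently been shown to be isotopic to algebraic curves. By examples of Moishezon, this can fail once cusps are allowed. An irreducible curve with nodes and ordinary cusps has three nonnegative invariants: its genus, its number of cusps, and its number of flexes. We prove that if the genus or the number of flexes is zero, then the curve is symplectically isotopic to an algebraic curve and is determined up to isotopy by these invariants. Together with the nodal theorem, this solves the isotopy problem on the whole boundary of the region allowed by Pl\"ucker's formulas. There is no restriction on the degree or on the number of cusps.
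\end{abstract}
\maketitle

\section{Introduction}

The symplectic isotopy problem asks which symplectic curves in $\cptwo$ can be deformed to algebraic curves without changing their singularities. For smooth curves, a line of work running from Gromov \cite{Gr} to Siebert and Tian \cite{ST} gave a positive answer through degree $17$. Barraud \cite{B} and Shevchishin \cite{Sh} treated nodal curves of low genus, and Starkston \cite{St} recast both problems in terms of Lagrangian disks. Both have now been solved in every degree: the smooth problem by Gu (see \cite[\S1.1]{LLS}), and the nodal problem by Li, Li and Sun \cite{LLS}.

The next case is that of curves with nodes and cusps. It is the case relevant to four-manifold topology, because cusps appear on the branch curves of Auroux's coverings of $\cptwo$ \cite{A1}. Here isotopy can fail: Moishezon \cite{Mo} found infinitely many inequivalent curves with the same numerical invariants. Auroux \cite[Questions 3.5 and 4.1]{A2} asked when it holds, and how such curves can be classified. Francisco \cite{F} studied the question under restrictions on the number of cusps. Golla and Starkston \cite{GS} studied the related case of rational curves all of whose singularities are unibranch.

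\begin{definition}
A \emph{curve with nodes and cusps} is a closed symplectic surface in $(\cptwo,\omega)$ with connected normalization, embedded except at finitely many points. At these points it is given by $y^2=x^2$ or $y^2=x^3$, in coordinates whose complex structure is tamed by the Fubini--Study form $\omega$. If it has degree $d\geq2$, geometric genus $g$ and $\kappa$ cusps, its \emph{class} and its \emph{number of flexes} are
\[
d^*=2d+2g-2-\kappa,\qquad \iota=3d+6g-6-2\kappa .
\]
\end{definition}

Such a curve is $J$-holomorphic for some tame $J$. Sikorav \cite{Si} proved Pl\"ucker's formulas for $J$-curves and suggested that they might bear on the isotopy problem. They imply $\iota\geq0$. Thus $(g,\kappa,\iota)$ lies in an octant, and this triple determines the degree and the number of nodes. Our main theorem settles the isotopy problem on all three faces of the octant.

\begin{theorem}\label{thm:main}
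Let $C\subset\cptwo$ be a curve with nodes and cusps, and suppose that one of $g$, $\kappa$, $\iota$ is zero. Then:
\begin{enumerate}
\item $C$ is symplectically isotopic to a complex algebraic curve.
\item Every curve with nodes and cusps having the same $(g,\kappa,\iota)$ is symplectically isotopic to $C$.
\end{enumerate}
\end{theorem}

The face $\kappa=0$ is the following theorem. We prove the other two cases.

\begin{theorem}[{\cite[Theorem 7.1]{LLS}}]\label{thm:nodal}
A symplectic immersion of a closed connected surface in $\cptwo$, whose only singularities are positive transverse double points, is isotopic through such immersions to an algebraic curve. Its isotopy class is determined by its degree and genus.
\end{theorem}

\begin{remark}
All the curves in Theorem \ref{thm:main} satisfy $\kappa<3d$, the classical condition that makes equisingular deformations unobstructed. We do not decide whether isotopy holds throughout that range. Moishezon's examples show that it does not hold throughout the octant.
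\end{remark}

\subsection{Rational and maximal cases}

The face $g=0$ consists of the rational curves, with any number of cusps up to the bound $3(d-2)/2$. The obstacle to the usual continuity argument is that many cusps can disappear at once, into a multiple component or into a single singular point. We prevent this by fixing the $d$ points where the curve meets a line, together with all $d^*$ of its tangent lines through a point of that line. In genus zero there is just enough room to impose these conditions and one more. This case does not use Theorem \ref{thm:nodal}.

The face $\iota=0$ consists of the maximal cuspidal curves, whose algebraic representatives are the duals of nodal curves. They occur in every genus. The dual of a general smooth curve of degree $n$ has $d=n(n-1)$ and $\kappa=3d-3n$, so Theorem \ref{thm:main} includes curves with $\kappa/3d$ arbitrarily close to $1$. These curves can also have large complement groups. For example, Theorem \ref{thm:main} and Zariski's computation \cite{Z} show that for every symplectic curve with $g=\iota=0$ and $d=2n-2$, the fundamental group of the complement is the $n$-strand braid group of the sphere. We reduce this face to Theorem \ref{thm:nodal} using the duality theory of Sikorav \cite{Si} and McKay \cite{Mc}.

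\subsection{Formulation via braid monodromy}\label{s:braid}

Project a $J$-holomorphic curve with nodes and cusps along the pencil of $J$-lines through a generic point. The monodromy factors the full twist in the braid group $B_d$ into conjugates of $\sigma_1$, $\sigma_1^2$ and $\sigma_1^3$, one for each tangency, node and cusp respectively. The \emph{braid monodromy type} is the class of this factorization under Hurwitz moves and simultaneous conjugation. It is constant in families in which the tangencies, nodes and cusps move continuously and stay distinct. Two of them may lie on the same line of the pencil, since their factors then have disjoint supports and commute.

Isotopies of singular curves are understood as in \cite{KK}: they are equisingular and of class $C^1$.

\begin{theorem}[{Kharlamov--Kulikov \cite[\S4]{KK}}]\label{thm:KK}
Two curves with nodes and cusps are symplectically isotopic if and only if they have the same braid monodromy type.
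\end{theorem}

We therefore only need to keep track of braid monodromy. Sections \ref{s:models}--\ref{s:rational} treat the case $g=0$, and Section \ref{s:dual} treats $\iota=0$. The letter $K$ denotes a constant which may change from line to line.

\section{Fibered models}\label{s:models}

We work with almost complex structures for which a projection is holomorphic, as in \cite{ST}. The holomorphic curve equation is then a single scalar equation.

\subsection{The equation}\label{s:equation}

Let $b\colon\C^2\to\C$ be smooth. A \emph{$b$-curve} over a connected open set $U\subset\C$ consists of a possibly disconnected Riemann surface $\Sigma$, a finite holomorphic branched covering $z\colon\Sigma\to U$, and a smooth function $w\colon\Sigma\to\C$ such that
\begin{equation}\label{eq:curve}
\bar\partial w=b(z,w)\,d\bar z .
\end{equation}
We require $w$ to separate the sheets over some point of $U$. On each sheet the \emph{slope} $s=w_z$ satisfies
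\begin{equation}\label{eq:slope}
s_{\bar z}=b_z+b_w s+b_{\bar w}\bar b .
\end{equation}

Near $p\in\Sigma$ choose a coordinate $t$ with $z=z_p+t^e$. We consider two kinds of \emph{difference} $h$.
\begin{itemize}
\item If $e\geq2$, let $h(t)=w(\zeta t)-w(t)$, where $\zeta=\exp(2\pi i/e)$.
\item If $p\neq p'$ are unramified points with the same image in $\C^2$, let $h$ be the difference of the two sheets. Here $e=1$.
\end{itemize}
In both cases $|h_{\bar t}|\leq K|h|$. Two sheets which agree on an open set agree along every continuation, so $h\not\equiv0$. By the similarity principle,
\[
h=\gamma t^k+O(|t|^{k+1}),\qquad\gamma\neq0 .
\]
In the first case we call $(e,k)$ the \emph{type} of $p$. In the second we call $k$ the \emph{contact order} of $p$ and $p'$. A point of type $(2,1)$ is a \emph{tangency}, and a point of type $(2,3)$ is a \emph{cusp}.

Since $w_{\bar t}=e\bar t^{e-1}b$, the Taylor polynomial of $w$ of degree $e$ is a holomorphic polynomial plus a multiple of $\bar t^e$. So at a ramified point $k\neq e$. If $k<e$, then $|s|$ is comparable to $|t|^{k-e}$. If $k>e$, then $s$ extends continuously to $p$, and $s(p)$ is the Taylor coefficient of $t^e$.

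Suppose $b$ has compact support. A $b$-curve over $\C$ is \emph{complete} if for large $|z|$ it consists of $d$ sheets
\[
w_j=a_jz+c_j+O(1/z),\qquad a_1,\dots,a_d\ \text{distinct}.
\]
We then compactify $\Sigma$ by adding points $q_1,\dots,q_d$. A complete curve is \emph{ordinary} if $\Sigma$ is a sphere, every ramified point is a tangency or a cusp, and every multiple point of the image consists of two unramified points with contact order one. An ordinary curve with $\kappa$ cusps has $d^*=2d-2-\kappa$ tangencies. Let $\tau_1,\dots,\tau_{d^*}$ be their $z$-coordinates. The \emph{constraints} of the curve are
\[
(a_1,\dots,a_d,\ c_1,\ \tau_1,\dots,\tau_{d^*})\in\C^N,\qquad N=d+d^*+1=3d-1-\kappa .
\]

\begin{lemma}\label{l:model}
Every rational curve with nodes and cusps has the braid monodromy type of an ordinary $b$-curve, for some compactly supported $b$.
\end{lemma}

\begin{proof}
Build a surface in $\C^2$ from the factorization in the usual way. Over disjoint small disks take the holomorphic models $w^2=(z-z_i)^k$, $k=1,2,3$, together with $d-2$ constant sheets. For large $|z|$ take $d$ lines through the origin. The factorization says that these pieces can be joined by $d$ disjoint smooth sheets over the remaining region. The normalization is the same branched covering of the sphere as for the given curve, so it is a sphere. The function $w_{\bar z}$ has compact support in the embedded part of the surface. Extend it to a compactly supported function $b$ on $\C^2$.
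\end{proof}

We fix this $b$ and consider the equations with right hand side $ub$, for $u\in[0,1]$. At $u=0$ complete curves are algebraic.

\subsection{Variations}\label{s:var}

Consider a complete $ub$-curve whose components are spheres. For a fixed covering $z$, the linearized equation is
\begin{equation}\label{eq:lin}
\bar\partial v=u\,(b_wv+b_{\bar w}\bar v)\,d\bar z .
\end{equation}
On one component, allow $v$ simple poles at $n\geq0$ chosen points among the $q_j$. Then \eqref{eq:lin} is a real linear Cauchy--Riemann equation on a line bundle of degree $n$ over the sphere. The operator is onto, its kernel has real dimension $2n+2$, and a nonzero solution has $n$ zeros counted with positive multiplicities \cite{Gr,HLS}. Each prescribed order of vanishing imposes at most two real conditions. Hence:
\begin{enumerate}[label=(L)]
\item\label{L} For an effective divisor $Z$ of degree $n$ away from the $q_j$, the solutions vanishing on $Z$ form a real plane. Its nonzero elements have zero divisor exactly $Z$.
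\end{enumerate}
In particular, there is a unique solution without poles having a given value at a given point.

Fix the degrees of the components and the ramification indices. Mark all the ramified points, and possibly finitely many others. The values $z_p$ at the marked points are local coordinates on the space of such marked coverings. By the surjectivity above, the pairs consisting of $u\in\R$ and a marked complete $ub$-curve form a finite dimensional manifold $\mathcal R$. The Taylor coefficients of $w$ at the marked points are smooth functions on $\mathcal R$.

Let $\xi$ be a tangent vector to $\mathcal R$ with $\dot u=0$, and let $v$ be the derivative of $w$ along $\xi$ at fixed $z$. It solves \eqref{eq:lin} away from the ramified points, with at most simple poles at the $q_j$. Near a marked point $p$,
\begin{equation}\label{eq:v}
v=\dot w-s\,\dot z_p-ub\,\overline{\dot z_p},
\end{equation}
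where $\dot w$ is the derivative at fixed $t$ and is smooth. If $v=0$ and all $\dot z_p=0$, then $\xi=0$.

\begin{lemma}\label{l:order}
Let $h$ be a difference of order $k$ at marked points, and let $h^v$ be the corresponding difference of $v$. Suppose $\dot h=O(|t|^k)$. If $h$ involves two points $p,p'$, suppose also that $\dot z_p=\dot z_{p'}$. Then $h^v$ has order exactly $k-e$ if $\dot z_p\neq0$, and order at least $k$ if $\dot z_p=0$.
\end{lemma}

\begin{proof}
The corresponding difference of slopes is $h_t/(et^{e-1})$, and the difference of the values of $b$ is $O(|h|)$. So \eqref{eq:v} gives
\[
h^v=-\dot z_p\Big(\tfrac ke\,\gamma\,t^{k-e}+O(|t|^{k-e+1})\Big)+O(|t|^k).\qedhere
\]
\end{proof}

\section{Degenerate curves}\label{s:limits}

This section describes the limits of ordinary curves with fixed constraints. Keeping the sheets apart near infinity and comparing with concurrent lines is also a feature of \cite{LLS}. The additional input here is control of the slope.

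We use a consequence of the Cauchy--Pompeiu formula. Let $F$ be a bounded vector valued function on a closed disk of radius $\rho$, smooth away from finitely many interior points, with $F_{\bar z}$ bounded. Then $F$ extends continuously and
\begin{equation}\label{eq:CP}
\sup|F|\leq\sup_{\partial}|F|+4\rho\sup|F_{\bar z}| .
\end{equation}
On a smaller disk, its modulus of continuity is controlled by $\sup|F|$ and $\sup|F_{\bar z}|$.

\subsection{Clusters}

Let $C_n$ be $b_n$-curves of degree $r$, with $\sup|b_n|$ bounded. Assume that the number of ramified points is bounded and that each is a tangency or a cusp. Over a disk, let $M=\sup|w|$ and let $P_m=\sum_iw_i^m$ be the power sums of the sheets, $1\leq m\leq r$. Then
\[
|(P_m)_{\bar z}|\leq KM^{m-1},\qquad M\leq K\max_m\sup|P_m|^{1/m}.
\]
By \eqref{eq:CP}, a bound for $w$ over the boundary circle gives a bound over the disk. The unordered $r$-tuples of values of $w$ are then equicontinuous in the interior.

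Suppose that the $w$ are locally bounded and that $b_n\to b_\infty$ smoothly away from finitely many vertical lines. After passing to a subsequence, the critical values converge to a finite set. Away from this set the coverings can be identified, and the sheets converge smoothly by elliptic regularity. The limit covering extends over the punctures, and so does the bounded solution $w$. In all our applications the limit sheets are separated over some point, so the limit is a $b_\infty$-curve.

Take a small disk about a limit $z_0$ of critical values, and a connected component $S_n$ of its preimage in the source of $C_n$. The boundary circles of $S_n$ surround certain points of the limit curve over $z_0$. Along a subsequence this set of points is independent of $n$. If $S_n$ has degree at least two, we call the set a \emph{cluster}. When the disk is shrunk, $S_n$ stays connected for large $n$. By equicontinuity, all points of a cluster therefore have the same image in $\C^2$.

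\begin{lemma}\label{l:cluster}
Suppose $b_n\to b_\infty$ smoothly near the image of a cluster.
\begin{enumerate}
\item If $S_n$ contains no tangency, then the slopes at the points of the cluster are finite and equal. If moreover the cluster consists of two unramified points, their contact order is at least $3$.
\item If $S_n$ contains exactly one tangency, and it lies over $z_0$, then either all the slopes are finite, or the cluster is a single point of type $(e,e-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon\in\{0,1\}$ be the number of tangencies, and let $s_i$ be the slopes of the sheets of $S_n$. Consider the polynomial in $\lambda$
\[
F_n(z)=(z-z_0)^\epsilon\prod_i(\lambda-s_i(z)).
\]
Its norm is comparable to $|z-z_0|^\epsilon\prod(1+|s_i|)$. For each $n$ this is bounded, because the slope is finite at a cusp, while a tangency gives two slopes of size $|z-z_0|^{-1/2}$. By \eqref{eq:slope}, $|(F_n)_{\bar z}|\leq K|F_n|$ with $K$ independent of $n$. On a small enough disk, \eqref{eq:CP} shows that the $F_n$ are uniformly bounded and equicontinuous. So they converge to the corresponding polynomial $F$ of the limit curve, and $F$ is continuous at $z_0$.

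Let $\nu$ be the sum of $\max(e-k,0)$ over the ramified points of the cluster. Then $|F|$ is comparable to $|z-z_0|^{\epsilon-\nu}$, so $\nu\leq\epsilon$. If $\nu=0$, all the slopes are finite. If $\nu=\epsilon$, then $F(z_0)\neq0$. Over a small disk, the values of the continuous map $s\colon S_n\to\cpone$ then lie close to the finite set of roots of $F(z_0)$ in $\cpone$. By connectedness they lie close to a single root, so all points of the cluster have the same slope. When $\nu=\epsilon=1$ this slope is infinite, which leaves room for only one point.

Finally, let the cluster consist of two unramified points with contact order $k$, and let $\epsilon=0$. Then $S_n$ is a connected double cover of the disk with two boundary circles, so it has at least two cusps. The function $(w_1-w_2)^2$ has winding number $2k$ on the boundary of the disk. Its zeros have positive index, and each cusp has index $3$. Hence $2k\geq6$.
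\end{proof}

\subsection{Rescaling}

Given distinct numbers $a_1,\dots,a_r$, fix $\eta>0$ such that the closed disks of radius $\eta$ about them are disjoint. We say that a curve is \emph{conical} over $z\neq0$ if its sheets there can be labeled so that
\begin{equation}\label{eq:cone}
|w_j-a_jz|\leq\eta|z|,\qquad j=1,\dots,r .
\end{equation}
There is no ramification over such a point.

\begin{lemma}\label{l:lines}
Let $C_n$ be as above, with connected source, over disks which exhaust $\C$. Suppose that $b_n\to0$ smoothly on compact subsets of $\{z\neq0\}$, that $C_n$ is conical over $|z|\geq1$, and that the $z$-coordinates of all tangencies tend to $0$. Then a subsequence converges to $r$ distinct lines through one point of the axis $z=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:cone}, a subsequence converges to a complete algebraic curve. By Lemma \ref{l:cluster}(1), its slope is finite over $z\neq0$. Consider the meromorphic function $w-zs$. It is finite over $z=\infty$. It is also finite over $z=0$, where $zs=tw_t/e$. So it is constant on each component, and each component is a line. The slopes of these lines are distinct by \eqref{eq:cone}.

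By Lemma \ref{l:cluster}(1) again, there is no cluster over $z\neq0$. Thus all critical values tend to $0$. Since the source of $C_n$ is connected, the $r$ points over $z=0$ form one cluster, and so they have the same image.
\end{proof}

\begin{lemma}\label{l:transverse}
The cluster in Lemma \ref{l:cluster}(2) does not consist of unramified points with pairwise distinct slopes.
\end{lemma}

\begin{proof}
Suppose it does, and call the slopes $a_1,\dots,a_r$. Translate the tangency of $S_n$ to the origin, and replace $w$ by $w-b_n(0,0)\bar z$. This preserves slopes and the form of \eqref{eq:curve}, and now $|b_n|\leq K(|z|+|w|)$ near the origin. The limit sheets are $a_jz+O(|z|^2)$.

Fix a small $\rho>0$. Let $\rho_n$ be the infimum of the radii $\rho'$ such that $S_n$ is conical over $\rho'\leq|z|\leq\rho$. Then $\rho_n\to0$. Also $\rho_n>0$, since $|w|$ is comparable to $|z|^{1/2}$ near the tangency. Equality holds in \eqref{eq:cone} somewhere on $|z|=\rho_n$.

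Rescale both coordinates by $1/\rho_n$. By Lemma \ref{l:lines}, a subsequence converges to lines $w=a_j'z$; their common point is the origin because every curve contains it. The equality in \eqref{eq:cone} gives $|a_j'-a_j|=\eta$ for some $j$.

On the other hand, $|(w_j/z)_{\bar z}|=|b_n|/|z|\leq K$ on $\rho_n\leq|z|\leq\rho$, with $K$ independent of $\rho$. By Stokes' theorem, the mean values of $w_j/z$ on the two boundary circles differ by at most $2K\rho$. These means tend to $a_j'$ and $a_j+O(\rho)$. For small $\rho$ this contradicts $|a_j'-a_j|=\eta$.
\end{proof}

We collect these properties in a definition.

\begin{definition}\label{d:config}
A \emph{configuration} is a complete $ub$-curve of degree $d$ whose components are spheres, together with disjoint nonempty finite subsets called clusters. The clusters contain all the ramified points, and $d^*$ of them are labeled $1,\dots,d^*$. We require the following.
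\begin{enumerate}
\item The graph with a vertex for each component and each cluster, and an edge for each point of a cluster, is a tree. The points of a cluster have the same image in $\C^2$. No cluster is a single unramified point.
\item In an unlabeled cluster the slopes are finite and equal. If it consists of two unramified points, their contact order is at least $3$.
\item A labeled cluster is a single point of type $(e,e-1)$, or else has finite slopes. It does not consist of unramified points with pairwise distinct slopes.
\end{enumerate}
The constraints of a configuration are defined as before, with $\tau_i$ the $z$-coordinate of the cluster labeled $i$. An ordinary curve is regarded as a configuration whose labeled clusters are its tangencies and whose unlabeled clusters are its cusps.
\end{definition}

\begin{prop}\label{p:compact}
Let $C_n$ be ordinary $u_nb$-curves, $u_n\in[0,1]$, all with the same constraints, and suppose the $\tau_i$ are distinct. Then a subsequence converges to a configuration with these constraints.
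\end{prop}

\begin{proof}
Let $R_n$ be the infimum of the radii outside which $C_n$ is conical with respect to $a_1,\dots,a_d$. Suppose $R_n\to\infty$, and rescale both coordinates by $1/R_n$. The right hand side of the equation stays bounded, and its support shrinks to the origin. The tangencies tend to $z=0$. By Lemma \ref{l:lines}, a subsequence converges to lines through a point $(0,c)$.

Over $|z|\geq1$ the functions $w_j/z$ are holomorphic and uniformly bounded, so their expansions at infinity converge. Thus the slopes of the lines are the $a_j$, and $c=\lim c_1/R_n=0$. This contradicts the equality in \eqref{eq:cone} at a point of $|z|=1$.

Hence $R_n$ is bounded. A subsequence converges to a complete curve with the same $a_j$ and $c_1$. Its components are spheres and its graph is a tree, because the source of $C_n$ is a sphere. Since the $\tau_i$ are distinct, each $S_n$ contains at most one tangency, and this labels the clusters. The remaining conditions are Lemmas \ref{l:cluster} and \ref{l:transverse}.
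\end{proof}

\section{Building an isotopy from fixed tangent lines}\label{s:rational}

\subsection{Generic constraints}

\begin{prop}\label{p:generic}
\leavevmode
\begin{enumerate}
\item The parameter $u$ and the constraints are local coordinates on the space of ordinary curves with $\kappa$ cusps.
\item For almost every point of $\C^N$, every configuration with these constraints and with $u\in[0,1]$ is an ordinary curve.
\end{enumerate}
\end{prop}

\begin{proof}
Sort the configurations by their discrete data: the degrees of the components, the labeled tree, the types of the ramified points, and the contact orders of pairs of unramified points in a cluster. This gives countably many strata. Each lies in a manifold $\mathcal R$ of Section \ref{s:var}, where it satisfies the following smooth equations:
\begin{itemize}
\item the points of each cluster have the same image;
\item each difference $h$ vanishes to at least its prescribed order;
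\item the points of each unlabeled cluster have the same Taylor coefficient of $t^e$, that is, the same slope.
\end{itemize}
At a point of the stratum, let $T$ be the space of tangent vectors to $\mathcal R$ which satisfy the linearized equations and have $\dot u=0$ and all $\dot\tau_i=0$.

Let $\mathcal V$ be the space of solutions of \eqref{eq:lin} which have at most simple poles at the $q_j$, have no other poles, and take the same value at all points of each cluster. Moving outward along the tree from one component, we prescribe one value on each new component. So $\dim_\R\mathcal V=2d+2$.

We claim that $\xi\mapsto v$ embeds $T$ in $\mathcal V$. At a labeled cluster $\dot z_p=0$, and at an unlabeled cluster the slopes are finite and equal. In both cases \eqref{eq:v} shows that $v$ is bounded, hence smooth, and has the same value at all points of the cluster. Every cluster carries at least one difference $h$. So if $v=0$, then Lemma \ref{l:order} gives $\dot z_p=0$ for all $p$, and $\xi=0$. This proves the claim.

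For an ordinary curve, $\mathcal R$ has real dimension $2(3d-1)=2(\kappa+N)$ at fixed $u$. The equations are $w_t(p)=0$ at the $\kappa$ cusps. If $\xi\in T$ preserves the $a_j$ and $c_1$, then $v$ has no poles and vanishes at $q_1$, so $\xi=0$. Being ordinary is an open condition on solutions of these equations. Thus (1) follows from the inverse function theorem.

For (2) it suffices to prove $\dim T\leq2d$ at every configuration which is not ordinary. Indeed, the linearized equations then have at most $2d+2d^*+1=2N-1$ independent solutions when $u$ and the $\tau_i$ may vary. So the stratum is locally contained in a submanifold of dimension at most $2N-1$, whose image in $\C^N$ has measure zero.

We find a real plane in $\mathcal V$ which meets $T$ only in $0$. Let $p$ be a point of a cluster, and let $1\leq n\leq e$. The component of $p$ has degree at least $e$. By \ref{L} it carries a plane of solutions whose nonzero elements vanish to order exactly $n$ at $p$. Extend these along the tree by solutions without poles. This gives a plane $\mathcal V(p,n)\subset\mathcal V$ whose elements vanish identically near the other points of the cluster of $p$. In each of the following cases we choose $p$ and $n$, and suppose that $0\neq v\in\mathcal V(p,n)\cap T$.

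\emph{Case 1: $p$ has type $(e,k)$ and is neither a tangency nor a cusp.} Since $k\geq e-1$, we have $k\geq2$. If $k\neq e+1$, take $n=1$. If $k=e+1$, then $e\geq3$ and we take $n=2$. In both cases $h^v$ has order $n$, while $n<k$ and $n\neq k-e$. This contradicts Lemma \ref{l:order}.

\emph{Case 2: $p$ is a cusp in a labeled cluster.} Take $n=1$. Lemma \ref{l:order} gives $\dot z_p\neq0$, contrary to $\dot\tau_i=0$.

\emph{Case 3: $p$ is a cusp in an unlabeled cluster containing another point $p'$.} Take $n=2$. Then $h^v=O(|t|^3)$, so $\dot z_p=0$ and $v=\dot w$ near the cluster. The slope at $p$ therefore has nonzero derivative, while the slope at $p'$ has zero derivative. This violates the linearized equations.

\emph{Case 4: a cluster consists of unramified points.} By Definition \ref{d:config}, it contains points $p\neq p'$ with the same slope. Their contact order $k$ is at least $2$. Take $n=1$. Then $h^v$ has order one, so $k=2$ and $\dot z_p\neq0$. Thus the cluster is unlabeled, and since $k=2$ it contains a third point $p''$. Lemma \ref{l:order} applied to $p'$ and $p''$ gives $\dot z_p=\dot z_{p'}=0$, a contradiction.

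If none of these cases occurs, every cluster is a labeled tangency or an unlabeled cusp, and $\Sigma$ is connected. The curve can then fail to be ordinary only at a multiple point. Mark two or three of its preimages as below. Add the equations saying that they have the same image and, when they are unramified, that their contact orders persist. The new space $T$ still embeds in $\mathcal V$, which is defined using the original clusters. There are three possibilities.
\begin{itemize}
\item A ramified point $p$ has the same image as another point $p'$. If $v\in T$ vanishes on $2p$, then $\dot z_p=0$ and so $v(p')=v(p)=0$.
\item Two unramified points $p,p'$ have the same image and slope. If $v\in T$ vanishes at $p$, then $v(p')=0$ by \eqref{eq:v}.
\item Three unramified points $p,p',p''$ have the same image and distinct slopes. If $v\in T$ vanishes on $p+p''$, then $\dot z_p=0$ by Lemma \ref{l:order} and so $v(p')=0$.
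\end{itemize}
Each time, \ref{L} gives a plane of solutions vanishing on the stated divisor whose nonzero elements do not vanish at $p'$. Hence $\dim T\leq2d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1) for $g=0$]
Represent the braid monodromy type of $C$ by an ordinary $b$-curve, using Lemma \ref{l:model}. By Proposition \ref{p:generic}(1), we can deform it so that the $\tau_i$ are distinct and the constraints are as in Proposition \ref{p:generic}(2). Now keep the constraints fixed and decrease $u$ from $1$. Proposition \ref{p:generic}(1) gives a locally unique path of ordinary $ub$-curves.

Suppose the path is defined for $u\in(u_0,1]$, with $u_0\geq0$. By Proposition \ref{p:compact} it converges along a sequence $u_n\to u_0$ to a configuration, and this configuration is an ordinary curve. Each $S_n$ is then a planar double cover of a disk with one boundary circle, so it has exactly one ramified point. Hence the coverings converge, and by elliptic regularity the convergence takes place in $\mathcal R$. Proposition \ref{p:generic}(1) at the limit continues the path through $u_0$.

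The path therefore reaches $u=0$, where it is an algebraic curve with nodes and cusps. The braid monodromy type is constant along the path, and Theorem \ref{thm:KK} gives the isotopy.
\end{proof}

\subsection{Uniqueness}

Theorem \ref{thm:main}(2) for $g=0$ now follows from an algebraic statement.

\begin{prop}\label{p:irred}
The rational algebraic curves of degree $d$ with nodes and $\kappa$ cusps form an irreducible family, if there are any.
\end{prop}

\begin{proof}
Let $\mathcal P_m$ be the space of polynomials of degree at most $m$, regarded as binary forms. Taking Wronskians defines a morphism $W$ from any Grassmannian of subspaces of $\mathcal P_m$ to a projective space. This morphism is finite, because it is given by a base point free subsystem of the Pl\"ucker system; compare \cite{EH}.

Let $\mathcal Z_{d,\kappa}$ be the variety of pairs $(V,Q)$, where $V\subset\mathcal P_d$ is a base point free three dimensional subspace and $Q$ is a squarefree form of degree $\kappa$, up to scale, at whose roots the map $\cpone\to\cptwo$ defined by $V$ has zero differential. Each root imposes a Schubert condition of codimension two and is free to move. So every component has complex dimension at least $3d-6-\kappa=\kappa+\iota$. We have $W(V)=Q^2\Phi$ with $\deg\Phi=\iota$. Since $W$ is finite, every component has dimension exactly $\kappa+\iota$ and dominates the space of pairs $(Q,\Phi)$. The curves in the proposition come from a Zariski open subset of $\mathcal Z_{d,\kappa}$, together with a choice of basis of $V$.

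First let $\kappa\leq d-2$. We may restrict to the dense set where the roots $t_i$ of $Q$ are finite. There are unique numbers $\lambda_i$ such that $V$ is annihilated by the functionals
\[
\ell_i(F)=F'(t_i)-\lambda_iF(t_i).
\]
After ordering the roots, the locus where the $\ell_i$ are independent on $\mathcal P_d$ is open in a Grassmann bundle over an open subset of $\C^{2\kappa}$. So it is irreducible. We show that its complement is too small to contain a component.

Suppose $\sum\mu_i\ell_i=0$ with the $\mu_i$ not all zero, and write
\[
\sum_i\mu_i\Big(\frac1{(t-t_i)^2}-\frac{\lambda_i}{t-t_i}\Big)=\frac G{Q^2}.
\]
The residue of $FG\,dt/Q^2$ at $t_i$ is $\mu_i\ell_i(F)$. These residues sum to zero for all $F\in\mathcal P_d$, so $\deg G\leq2\kappa-d-2$. For $F\in V$ each residue vanishes, so $FG/Q^2=(H/Q)'$ for some $H\in\mathcal P_\kappa$. All such $H$ form a four dimensional space $Y$ containing $Q$, and up to scale
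\[
W(Y)=Q^4(G/Q^2)^3\,W(V)=G^3\Phi .
\]
The pair $(G,\Phi)$ depends on at most $(2\kappa-d-2)+\iota=2d-8$ parameters and determines $Y$ up to finitely many choices. Choosing $Q\in Y$ adds three parameters, and then $V$ is determined. The total is at most $2d-5$, which is less than $3d-6-\kappa$. So $\mathcal Z_{d,\kappa}$ is irreducible.

Now let $\kappa>d-2$, so that $\iota\leq d^*-2$. On a dense open subset of each component, $Q\Phi$ is squarefree. There the dual curve has degree $d^*$ and has zero differential at the $\iota$ roots of $\Phi$, so it defines a point of $\mathcal Z_{d^*,\iota}$. This map is injective by biduality. Its target is irreducible of dimension $\kappa+\iota$ by the first case. Two different components would have overlapping images, so there is only one.
\end{proof}

\section{The dual case}\label{s:dual}

It remains to treat $\iota=0$. The space of $J$-lines need not carry a natural almost complex structure, so we work with Gromov's elliptic structures, a class which is closed under duality.

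A metric on an oriented four dimensional vector space identifies the Grassmannian of oriented planes with $S^2_+\times S^2_-$. A surface in the Grassmannian is \emph{elliptic} if it is the graph of a smooth map $S^2_-\to S^2_+$ whose derivative has norm less than one. This condition is independent of the metric. A \emph{tame elliptic structure} $E$ on $\cptwo$ is a smooth field of elliptic surfaces on whose planes $\omega$ is positive. The complex lines of a tame $J$ are an example. An $E$-curve is a possibly singular surface whose tangent planes belong to $E$, and an $E$-line is an $E$-curve of degree one.

\begin{theorem}[Sikorav \cite{Si}]\label{thm:Si}
Let $E$ be a tame elliptic structure on $\cptwo$.
\begin{enumerate}
\item At each point, the planes of $E$ cover the tangent space and are pairwise positively transverse.
\item The difference of two distinct tangent smooth branches of $E$-curves has a nonzero holomorphic leading term. The linearized equation is a real linear Cauchy--Riemann equation on the normal bundle.
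\item There is a unique $E$-line through two distinct points, and a unique $E$-line tangent to each plane of $E$.
\item The space of $E$-lines is again a projective plane with a tame elliptic structure $E^*$. Its taming form is isomorphic to a multiple of $\omega$, and its dual is the original plane. The tangent lines of an irreducible $E$-curve $D$ of degree at least two form an $E^*$-curve $D^*$, and $D^{**}=D$.
\item If $D$ has degree $m$ and genus $g$, and the differential of its parametrization has $\beta$ zeros counted with multiplicity, then $\deg D^*=2m+2g-2-\beta$. Ordinary bitangents and ordinary flexes of $D$ correspond to nodes and ordinary cusps of $D^*$.
\end{enumerate}
\end{theorem}

An $E$-curve with nodes and ordinary cusps has a braid monodromy type, defined by the pencil of $E$-lines through a generic point. The nongeneric points lie on finitely many curves, whose complement is connected, so the choice of point does not matter.

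Call $(E,D)$ a \emph{nodal pair} if $E$ is a tame elliptic structure and $D$ is an irreducible immersed $E$-curve whose only singularities are transverse double points.

\begin{lemma}\label{l:pairs}
Two nodal pairs of the same degree and genus are joined by a smooth path of nodal pairs.
\end{lemma}

\begin{proof}
We first make the nodes of a pair $(E,D)$ $\omega$-orthogonal. Let $P_1,P_2$ be bivectors representing the tangent planes at a node $x$. Fix a positive volume element, and define a two-form at $x$ by $\omega'(P)=(P_1+P_2)\wedge P$. By Theorem \ref{thm:Si}(1), $\omega'$ is positive on the planes of $E_x$. The two tangent planes are $\omega'$-orthogonal. The forms $(1-\theta)\omega+\theta\omega'$, $\theta\in[0,1]$, are positive on $E_x$ and hence nondegenerate. Write them as $A_\theta^*\omega$ for a path of linear maps with $A_0=I$.

In a chart centered at $x$, set $\phi_\theta(y)=A_{\theta\chi(|y|)}\,y$. Here $\chi$ takes values in $[0,1]$, equals $1$ near $0$, has small support, and has $|r\chi'(r)|$ small, like the cutoffs in \cite{Go,St}. Then $\phi_\theta$ is an isotopy whose differentials stay close to the path $A$. So $(\phi_{\theta*}E,\phi_\theta D)$ is a path of nodal pairs, at the end of which the node is $\omega$-orthogonal.

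Once all nodes are orthogonal, choose a compatible $J$ making $D$ holomorphic. For the associated metric, $E$ is at each point the graph of a map into the open hemisphere of $S^2_+$ centered at $\omega$. The $J$-complex lines are the graph of the constant map to the center. Multiplying distances from the center by a factor in $[0,1]$ is a $1$-Lipschitz self-map of the hemisphere. Composing with these maps deforms $E$ to $J$ through tame elliptic structures, and each of them contains the tangent planes of $D$.

We may thus assume that both pairs have compatible almost complex structures and orthogonal nodes. Theorem \ref{thm:nodal} gives an isotopy between the two curves. By \cite[Lemma 3.2]{St}, we can take its nodes to be orthogonal throughout. The compatible almost complex structures making such a curve holomorphic form a contractible space, so the isotopy lifts to a path of nodal pairs with the given ends.
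\end{proof}

Let $E_\theta$ be a smooth path of tame elliptic structures. Let $\mathcal M$ be the space of pairs $(\theta,D)$, where $D$ is an irreducible immersed $E_\theta$-curve of degree $m\geq2$ and genus $g$. The normal bundle of $D$ has degree $2g-2+3m$. By automatic transversality \cite{HLS}, the linearized operator is onto, and it remains onto after imposing vanishing on a divisor $Z$ of degree at most $3$. Hence $\mathcal M$ is a manifold, $\theta$ is a submersion, and the normal variations vanishing on $Z$ have real codimension $2\deg Z$.

\begin{lemma}\label{l:codim}
Each of the following conditions defines a subset of $\mathcal M$ which is covered by countably many smooth images of manifolds of dimension at most $\dim\mathcal M-2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Two branches of $D$ are tangent.
\item Three pairwise transverse branches of $D$ pass through one point.
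\item Some $E_\theta$-line has contact orders $k_i\geq2$ with $D$, at distinct points $p_i$ of the source, with $\sum(k_i-1)\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue as in Proposition \ref{p:generic}. Mark the points involved, and the line in case (c). Fix the exact contact orders, and bound the space of solutions of the linearized equations at fixed $\theta$.

For two branches with contact order $k$, the difference of their normal variations vanishes to order at least $k-1$. Its term of order $k-1$ determines the motion of the point of contact. This follows by differentiating the leading term $\gamma(z-z_0)^k$ given by Theorem \ref{thm:Si}(2). The motion of a transverse intersection is also determined by the normal variations. Thus the marked points contribute no additional dimensions.

In case (a), the normal variation has equal values at two points, which is a condition of real codimension two. In case (b), its values at three points come from one tangent vector to $\cptwo$, which has codimension $6-4=2$. In case (c), the variations which fix the line vanish on a divisor of degree three, and so have codimension at least six. Moving the line adds at most four dimensions.
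\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $\iota=0$]
Choose a tame $J$ making $C$ holomorphic. Identify the dual plane with $\cptwo$ by Theorem \ref{thm:Si}(4). Let $E_0$ be its elliptic structure, and let $D_0=C^*$. By Theorem \ref{thm:Si}(5), $D_0$ has degree $d^*$. Applying the same formula to $D_0$, the number of zeros of its differential is
\[
2d^*+2g-2-d=\iota=0 .
\]
So $D_0$ is immersed. By Lemma \ref{l:codim}, it deforms through immersed $E_0$-curves to a nodal one.

By Theorem \ref{thm:nodal} there is an irreducible nodal algebraic curve $D_1$ of degree $d^*$ and genus $g$. By Lemma \ref{l:codim} we may assume that it does not satisfy (c). Fix one such curve for each $(d^*,g)$. Lemma \ref{l:pairs} gives a path $E_\theta$ from $E_0$ to the standard structure, and a path in the corresponding manifold $\mathcal M$ from $(0,D_0)$ to $(1,D_1)$. By Lemma \ref{l:codim} we can perturb this second path, keeping its ends, so that its interior avoids conditions (a) and (c).

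Now take duals. The spaces of $E_\theta$-lines form a smooth family of projective planes, by Theorem \ref{thm:Si}(3) and automatic transversality. The tangent line maps of the curves vary smoothly along the path. Because (a) and (c) are avoided, every singular point of a dual curve comes from an ordinary bitangent or an ordinary flex, and so is a node or an ordinary cusp. The numbers of cusps and nodes are fixed by Theorem \ref{thm:Si}(5) and the genus formula. Hence these points move continuously, and a generic pencil stays generic for nearby parameters. The braid monodromy type of the dual curve is therefore constant along the path.

At one end the dual curve is $C^{**}=C$, with its $J$-lines. At the other it is the algebraic curve $D_1^*$, with the standard lines. By Theorem \ref{thm:KK}, $C$ is symplectically isotopic to $D_1^*$. Since $D_1$ depends only on $(d^*,g)$, both parts of the theorem follow.
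\end{proof}

\begin{thebibliography}{HLS}

\bibitem[A1]{A1} D. Auroux, \emph{Symplectic 4-manifolds as branched coverings of $\cptwo$}, Invent. Math. \textbf{139} (2000), 551--602.

\bibitem[A2]{A2} D. Auroux, \emph{Some open questions about symplectic 4-manifolds, singular plane curves, and braid group factorizations}, arXiv:math/0410119.

\bibitem[B]{B} J.-F. Barraud, \emph{Nodal symplectic spheres in $\cptwo$ with positive self-intersection}, Int. Math. Res. Not. (1999), 495--508.

\bibitem[EH]{EH} D. Eisenbud and J. Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent. Math. \textbf{74} (1983), 371--418.

\bibitem[F]{F} S. Francisco, \emph{Symplectic isotopy for cuspidal curves}, Ph.D. thesis, MIT, 2005.

\bibitem[GS]{GS} M. Golla and L. Starkston, \emph{The symplectic isotopy problem for rational cuspidal curves}, arXiv:1907.06787.

\bibitem[Go]{Go} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995), 527--595.

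\bibitem[Gr]{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem[HLS]{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. \textbf{7} (1997), 149--159.

\bibitem[KK]{KK} V. Kharlamov and Vik. S. Kulikov, \emph{On braid monodromy factorizations}, Izv. Math. \textbf{67} (2003), 499--534.

\bibitem[LLS]{LLS} J. Li, Y. Li and H.-Y. Sun, \emph{Symplectic isotopy of nodal plane curves and fillings of transverse links}, arXiv:2612.45384.

\bibitem[Mc]{Mc} B. McKay, \emph{Dual curves and pseudoholomorphic curves}, arXiv:math/0101017.

\bibitem[Mo]{Mo} B. Moishezon, \emph{The arithmetic of braids and a statement of Chisini}, Contemp. Math. \textbf{164} (1994), 151--175.

\bibitem[Sh]{Sh} V. Shevchishin, \emph{On the local Severi problem}, Int. Math. Res. Not. (2004), 211--237.

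\bibitem[ST]{ST} B. Siebert and G. Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. \textbf{161} (2005), 959--1020.

\bibitem[Si]{Si} J.-C. Sikorav, \emph{Dual elliptic structures on $\cptwo$}, arXiv:math/0008234.

\bibitem[St]{St} L. Starkston, \emph{A new approach to the symplectic isotopy problem}, arXiv:1709.02544.

\bibitem[Z]{Z} O. Zariski, \emph{On the Poincar\'e group of rational plane curves}, Amer. J. Math. \textbf{58} (1936), 607--619.

\end{thebibliography}
\end{document}
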